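\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\d{{\rm d}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\newcounter{thms}
\newtheorem{theorem}[thms]{Theorem}
\newtheorem{corollary}[thms]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[The full range for twisted paraproducts]{Sparse domination and the full range of exponents for twisted paraproducts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the twisted paraproduct maps $L^{q_1}(\R^2)\times L^{q_2}(\R^2)$ into $L^q(\R^2)$ whenever $1<q_1,q_2<\infty$ and $1/q=1/q_1+1/q_2$. This removes the restriction $q<2$ from Kova\v c's theorem and settles the range left open in his work. The result holds in every degree of multilinearity and for anisotropic symbols. We deduce it from a domination of the maximally truncated dyadic model by positive sparse forms, in a range of exponents which is optimal up to its boundary. The proof combines a stopping time iteration with a new local estimate for bounded inputs.
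\end{abstract}

\maketitle

\section{Introduction and main results}

By the Coifman--Meyer theorem, a multilinear multiplier with a Mikhlin symbol satisfies the Lebesgue space estimates suggested by H\"older's inequality. The classical proofs use the fact that all inputs are averaged in the same variables. This article concerns the operators that arise when each input is averaged in a variable of its own.

Fix $n\geq2$ and positive integers $\alpha=(\alpha_1,\dots,\alpha_n)$. Let $m$ be a function on $\R^n\setminus\{0\}$ satisfying
\begin{equation}\label{symbol}
|\partial^\beta m(\xi)|\leq\Big(\sum_{j=1}^n|\xi_j|^{1/\alpha_j}\Big)^{-\alpha\cdot\beta},\qquad|\beta|\leq\mathsf N,
\end{equation}
where $\mathsf N=\mathsf N(n)$ is sufficiently large. Write $\mathcal F_j$ for the Fourier transform in the $j$-th variable. For Schwartz functions on $\R^n$, set
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^n}m(\xi)\prod_{j=1}^n\mathcal F_jf_j(x_1,\dots,\xi_j,\dots,x_n)\,e^{2\pi ix\cdot\xi}\,\d\xi.
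\]
If $m$ is the Fourier transform of a kernel $\mathcal K$, this is the singular integral
\[
\int_{\R^n}\prod_{j=1}^nf_j(x-t_je_j)\,\mathcal K(t)\,\d t.
\]
For $n=2$ and $\alpha=(1,1)$, it is the \emph{twisted paraproduct}. It appeared in the work of Demeter and Thiele \cite{DeT} as the degenerate case of the two-dimensional bilinear Hilbert transform which their time-frequency analysis did not reach. The first bounds were obtained by Kova\v c \cite{Ko}, and extended to small exponents by means of Bernicot's fiberwise Calder\'on--Zygmund decomposition \cite{Be}. The anisotropic version is due to Christ, Durcik and Roos \cite{CDR}.

\begin{theorem}[\cite{Ko,Be,CDR}]\label{ThmK}
Let $n=2$ and let $m$ satisfy \eqref{symbol}. Then $T_m$ maps $L^{q_1}\times L^{q_2}$ into $L^q$ provided that
\[
1<q_1,q_2<\infty,\qquad\frac1q=\frac1{q_1}+\frac1{q_2}>\frac12.
\]
\end{theorem}

Kova\v c also showed that the estimate can fail when exactly one of $q_1,q_2$ is infinite. He left open the remaining region, where $q_1,q_2<\infty$ and $q\geq2$. To our knowledge, no estimate in this region has been obtained since. The recent bound for the triangular Hilbert transform \cite{OA} concerns a more singular operator, but at the point $q_1=q_2=3$, which lies in the range of Theorem \ref{ThmK}. For $n\geq3$, estimates with restricted exponents come from the work of Durcik and Roos \cite{DR} and from the theory of forms with cubical structure \cite{DuT,DST}.

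Our first result removes these restrictions.

\begin{theorem}\label{ThmMain}
Let $n\geq2$ and let $m$ satisfy \eqref{symbol}. Whenever
\begin{equation}\label{range}
1<q_1,\dots,q_n<\infty,\qquad\frac1q=\sum_{j=1}^n\frac1{q_j},
\end{equation}
there is a constant $C=C(n,\alpha,q_1,\dots,q_n)$ such that
\[
\|T_m(f_1,\dots,f_n)\|_q\leq C\prod_{j=1}^n\|f_j\|_{q_j}.
\]
\end{theorem}

Theorem \ref{ThmMain} is derived from a stronger statement about a dyadic model. For $k\in\Z$, let $\D_k$ be the collection of boxes $I_1\times\dots\times I_n$, where $I_j$ is a dyadic interval of length $2^{-\alpha_jk}$. We call $k$ the \emph{generation} of these boxes and of their sides, and put $\D=\bigcup_k\D_k$. Let $\E^j_k$ be the operator which averages in the $j$-th variable only, over the intervals of generation $k$. For integers $s<t$, define
\[
\Pi_{s,t}(\vec f\,)=\sum_{k=s}^{t-1}\big(\E^1_{k+1}f_1-\E^1_kf_1\big)\prod_{j=2}^n\E^j_kf_j,\qquad\Pi^*(\vec f\,)=\sup_{s<t}|\Pi_{s,t}(\vec f\,)|,
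\]
where $\vec f=(f_1,\dots,f_n)$.

A collection $\mathcal S\subset\D$ is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\geq|Q|/2$. We write $\av f_{p,Q}=(|Q|^{-1}\int_Q|f|^p)^{1/p}$. A tuple $(p_0,\dots,p_n)\in(1,\infty)^{n+1}$ is \emph{admissible} if
\begin{equation}\label{adm}
\frac1{p_0}+\sum_{1\leq j\leq n,\ j\neq i}\frac1{p_j}<1,\qquad i=1,\dots,n.
\end{equation}

\begin{theorem}\label{ThmSparse}
Let $(p_0,\dots,p_n)$ be admissible. There is a constant $C$ such that, for all $f_j\in L^{p_j}_{\rm loc}(\R^n)$, $0\leq j\leq n$,
\begin{equation}\label{sparse}
\int_{\R^n}\Pi^*(\vec f\,)\,|f_0|\leq C\sup_{\mathcal S\ \mathrm{sparse}}\ \sum_{Q\in\mathcal S}|Q|\prod_{j=0}^n\av{f_j}_{p_j,Q}.
\end{equation}
\end{theorem}

\begin{corollary}\label{CorLp}
The operator $\Pi^*$ maps $L^{q_1}\times\dots\times L^{q_n}$ into $L^q$ for all exponents satisfying \eqref{range}.
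\end{corollary}

For $n=2$, Kova\v c's single tree estimate \cite{Ko} corresponds to the tuple $(2,2,2)$, without maximal truncation. Sparse bounds for more general dyadic forms of this kind were proved by Stip\v ci\'c \cite{St}. Theorem \ref{ThmSparse} allows $p_0$ to be arbitrarily close to $1$, and this is what gives access to large $q$. We prove sparse domination only for the dyadic model; it is the Lebesgue space estimates that are transferred to $T_m$.

\begin{remark}[Sharpness of Theorem \ref{ThmSparse}]
Suppose that the left side of \eqref{adm} equals $\sigma>1$ for some $i$. Let $0<\delta<1/2$. On $Q_0=[0,1)^n$ put $f_i=\one_{\{x_i\geq1/2\}}$, and $f_j=\one_{\{x_i<\delta\}}$ for the other indices $0\leq j\leq n$. If $i\neq1$, multiply $f_1$ by $\one_{\{x_1\geq1/2\}}$. Extend all functions by zero. Then $\int|\Pi_{0,1}(\vec f\,)|f_0\geq\delta/4$. A box on which neither $f_0$ nor $f_i$ vanishes identically contains $Q_0$, so the right side of \eqref{sparse} is $O(\delta^\sigma)$. Hence \eqref{sparse} fails, and \eqref{adm} is necessary except possibly for the cases of equality.
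\end{remark}

\subsection*{Structure of the article and proof techniques}
The scheme of proof is the one introduced by Culiuc, Di Plinio and Ou \cite{CDO} for the bilinear Hilbert transform. One selects stopping boxes for maximal functions of the inputs, bounds the contribution of the scales above them by a localized estimate, and iterates inside the stopping boxes. The domination is stated for forms because each step gains only a limited amount of integrability. Sparse forms have recently been used to enlarge a range of exponents also in \cite{Hu}.

The localized estimate of \cite{CDO} is a wave packet embedding. Here its place is taken by Proposition \ref{PropBdd}: on a box, the paraproduct of bounded functions belongs to $L^R$ for every $R<\infty$. To prove it, we test against a set of measure $\delta$, and cut the scales by a second family of stopping times into a number of blocks which is polynomial in $1/\delta$. Inside the blocks we use a weighted version of the telescoping argument of \cite{Ko}; see also \cite{KS}. The terms responsible for the restriction $q<2$ then carry a small factor. Reassembling the blocks costs only an arbitrarily small power of their number.

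Section \ref{SecRed} reduces Theorem \ref{ThmMain} to Corollary \ref{CorLp}, following \cite{Ko}. Section \ref{SecVar} contains auxiliary facts on variation norms, including the passage from two to $n$ inputs, which is the second order expansion of rough path theory \cite{Ly,Gu}. For martingales in a single filtration, the variational estimates needed for such expansions are in \cite{DMT,KZ}. Proposition \ref{PropBdd} is proved in Section \ref{SecBdd}, Theorem \ref{ThmSparse} in Section \ref{SecSparse}, and Corollary \ref{CorLp} in Section \ref{SecCor}.

\subsection*{Notation}
We put $D=2^{\alpha_1+\dots+\alpha_n}$, the number of children of a box, and $\mathrm M_jf=\sup_k\E^j_k|f|$. For a sequence $X$ we write $\Delta X_k=X_{k+1}-X_k$. Implied constants may depend on $n$, $\alpha$, the exponents and $\eps$. They never depend on the number of generations involved.

\section{Reduction to dyadic paraproducts}\label{SecRed}

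In this section we prove Theorem \ref{ThmMain}, assuming Corollary \ref{CorLp}.

Let $\varphi$ be a Schwartz function on $\R$ with integral one. Let $P_k$ be convolution in the $j$-th variable with $2^{\alpha_jk}\varphi(2^{\alpha_jk}\cdot)$. Then
\begin{equation}\label{JSW}
\Big\|\Big(\sum_k|P_kf-\E^j_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}
For a fixed smooth, compactly supported $\varphi$, this is the inequality of Jones, Seeger and Wright \cite{JSW}, applied on each line. The general case follows from the Littlewood--Paley inequality for functions of integral zero. In particular, the constant is controlled by a fixed Schwartz seminorm of $\varphi$.

Choose a smooth function $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\phi_{j,k}(\xi)=\phi(2^{-\alpha_jk}\xi_j)$. The functions
\[
\chi_{i,k}=(\phi_{i,k+1}-\phi_{i,k})\prod_{j<i}\phi_{j,k+1}\prod_{j>i}\phi_{j,k},\qquad1\leq i\leq n,\quad k\in\Z,
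\]
sum to $1$ away from the origin. By dominated convergence and Fatou's lemma, it suffices to treat the symbol $m\sum_{s\leq k<N}\chi_{i,k}$ for a fixed $i$, uniformly in $s<N$.

In the variables $2^{-\alpha_jk}\xi_j$, the support of $\chi_{i,k}$ is a fixed compact set not containing the origin. Multiply the rescaled $m$ by a fixed cutoff equal to $1$ on this set, and expand in a Fourier series. By \eqref{symbol}, our operator becomes a sum over $\mu\in\Z^n$, with coefficients $O((1+|\mu|)^{-\mathsf N})$, of operators
\[
T=\sum_kc_k\,Q_kf_i\prod_{j\neq i}P_{j,k}f_j.
\]
Here $|c_k|\leq1$, and $c_k=0$ unless $s\leq k<N$. The $P_{j,k}$ are as in \eqref{JSW}, and $Q_k$ is a smooth Littlewood--Paley operator in the $i$-th variable whose symbol is supported where $2^{\alpha_ik}\leq|\xi_i|\leq2^{\alpha_i(k+1)+1}$. The Schwartz seminorms of the generating functions grow polynomially in $\mu$. Since $q>1/n$ and $\mathsf N$ is large, it is enough to bound $T$ with a constant of fixed polynomial growth in $\mu$. We allow such growth for the rest of this section.

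Put $g=\sum_kc_kQ_kf_i$ and $Y_k=\sum_{l<k}c_lQ_lf_i$. By Mikhlin's theorem, $\|g\|_{q_i}\lesssim\|f_i\|_{q_i}$. If $P_k^0$ has symbol $\phi_{i,k}$, then
\[
Y_k-P_k^0g=c_{k-1}(1-P_k^0)Q_{k-1}f_i-c_kP_k^0Q_kf_i.
\]
Together with \eqref{JSW}, this shows that the sequences
\[
r_{i,k}=Y_k-\E^i_kg,\qquad r_{j,k}=P_{j,k}f_j-\E^j_kf_j\quad(j\neq i)
\]
satisfy $\|r_j\|_{L^{q_j}(\ell^2)}\lesssim\|f_j\|_{q_j}$ for all $j$. With $\Phi_k=\prod_{j\neq i}\E^j_kf_j$ and sums over $s\leq k<N$,
\[
T=\sum_k(\E^i_{k+1}g-\E^i_kg)\Phi_k+\sum_k(r_{i,k+1}-r_{i,k})\Phi_k+\sum_kc_kQ_kf_i\Big(\prod_{j\neq i}P_{j,k}f_j-\Phi_k\Big).
\]
The first sum is bounded by Corollary \ref{CorLp}, after a permutation of the coordinates. Sum by parts in the second, and apply the Cauchy--Schwarz inequality to the second and third. Both are pointwise at most a constant times
\[
\big(\|r_i\|_{\ell^2}+\|(Q_kf_i)_k\|_{\ell^2}\big)\prod_{j\neq i}\Big(\mathrm M_jf_j+\|r_j\|_{\ell^2}+\|(\E^j_{k+1}f_j-\E^j_kf_j)_k\|_{\ell^2}\Big).
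\]
The factor involving $f_j$ has $L^{q_j}$ norm $\lesssim\|f_j\|_{q_j}$. H\"older's inequality completes the reduction.

\section{Variation norms and truncations}\label{SecVar}

Let $Z=(Z_{s,t})_{0\leq s<t\leq N}$ be a real array. For $r\geq1$, define
\[
V_r(Z;s,t)=\max\Big(\sum_a|Z_{s_a,t_a}|^r\Big)^{1/r},
\]
the maximum being over all $s\leq s_1<t_1\leq s_2<t_2\leq\dots\leq t$. Put $V_r(Z)=V_r(Z;0,N)$. For a sequence $X$, the same notation refers to the array $X_t-X_s$. The function $\omega(s,t)=V_r(Z;s,t)^r$ is \emph{superadditive}, that is, $\omega(s,t)+\omega(t,u)\leq\omega(s,u)$.

Let $\Sigma_K(Z)$ be the maximum of $\sum_a|Z_{s_a,t_a}|$ over such families with at most $K$ intervals. In any family, the $K$-th largest term is at most $\Sigma_K(Z)/K$. Grouping the terms dyadically by rank gives
\begin{equation}\label{rank}
V_{5/4}(Z)\leq\sum_{l\geq0}2^{-l/5}\,\Sigma_{2^l}(Z).
\end{equation}

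Besides Doob's maximal inequality and Burkholder's square function inequality, we use L\'epingle's inequality \cite{Le}: every martingale $(X_k)_{0\leq k\leq N}$ satisfies
\begin{equation}\label{lep}
\|V_r(X)\|_R\lesssim\|X_N\|_R,\qquad r>2,\quad1<R<\infty.
\end{equation}

The next lemma is Young's argument \cite{Yo}.

\begin{lemma}\label{LemYoung}
Let $\omega\geq0$ be superadditive and $\theta>0$. Suppose that $|\Xi_{s,t}+\Xi_{t,u}-\Xi_{s,u}|\leq\omega(s,u)^\theta$ for all $s<t<u$. Then, for $u_0<\dots<u_M$,
\[
\Big|\sum_{l=0}^{M-1}\Xi_{u_l,u_{l+1}}-\Xi_{u_0,u_M}\Big|\leq\omega(u_0,u_M)^\theta\sum_{l=1}^{M-1}\Big(\frac2l\Big)^\theta.
\]
\end{lemma}

\begin{proof}
If a partition has $l$ interior points, one of them has neighbors $u<u'$ with $\omega(u,u')\leq2\omega(u_0,u_M)/l$. Removing it changes the sum by at most $\omega(u,u')^\theta$. Repeat until no interior point is left.
\end{proof}

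The \emph{area} of two sequences $X,Y$ is the array
\[
A_{s,t}(X,Y)=\sum_{k=s}^{t-1}(X_k-X_s)\Delta Y_k.
\]
It satisfies $A_{k,k+1}=0$ and
\begin{equation}\label{chen}
A_{s,u}=A_{s,t}+A_{t,u}+(X_t-X_s)(Y_u-Y_t),\qquad s<t<u.
\end{equation}

\begin{lemma}\label{LemRough}
Let $X^1,\dots,X^n$ be real sequences bounded by $1$, and let $A^j=A(X^j,X^1)$. For $0\leq s<t\leq N$,
\[
\Big|\sum_{k=s}^{t-1}\Delta X^1_k\prod_{j=2}^nX_k^j\Big|\lesssim1+\sum_{j=1}^nV_{5/2}(X^j)^3+\sum_{j=2}^nV_{5/4}(A^j)^{3/2}.
\]
\end{lemma}

\begin{proof}
Put $\Phi_k=\prod_{j\geq2}X_k^j$ and $\Phi^j_k=\prod_{i\geq2,\,i\neq j}X_k^i$. Define
\begin{align*}
\Xi_{s,t}&=\Phi_s(X^1_t-X^1_s)+\sum_{j\geq2}\Phi_s^jA^j_{s,t},\\
\omega(s,t)&=\sum_{j\geq1}V_{5/2}(X^j;s,t)^{5/2}+\sum_{j\geq2}V_{5/4}(A^j;s,t)^{5/4}.
\end{align*}
The sum to be estimated is $\sum_k\Xi_{k,k+1}$. By \eqref{chen}, $\Xi_{s,t}+\Xi_{t,u}-\Xi_{s,u}$ equals
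\[
\Big(\Phi_t-\Phi_s-\sum_{j\geq2}\Phi_s^j(X_t^j-X_s^j)\Big)(X_u^1-X_t^1)+\sum_{j\geq2}(\Phi_t^j-\Phi_s^j)A^j_{t,u}.
\]
By Taylor's formula, this is $O(\omega(s,u)^{6/5})$. Also $|\Xi_{s,t}|\lesssim1+\omega(s,t)^{4/5}$. Apply Lemma \ref{LemYoung} with $\theta=6/5$.
\end{proof}

We shall also need a dyadic form of the fiberwise decomposition of \cite{Be}.

\begin{lemma}\label{LemTrunc}
Fix $j$, integers $s<N$, a locally integrable $f$, and $\lambda>0$. There is a function $f^\lambda$ with $|f^\lambda|\leq\min\{D\lambda,\mathrm M_jf\}$ and the following property. If $s\leq t\leq N$ and $\max_{s\leq k\leq t}\E_k^j|f|(x)\leq\lambda$, then
\[
\E_k^jf^\lambda(x)=\E_k^jf(x),\qquad s\leq k\leq t.
\]
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the least $k\in[s,N]$ with $\E_k^j|f|(x)>\lambda$, or $N$ if there is none. Put $f^\lambda=\E^j_\rho f$ where $\E_s^j|f|\leq\lambda$, and $f^\lambda=0$ elsewhere. The bound follows from $\E^j_k|f|\leq D\,\E^j_{k-1}|f|$, and the identity from optional stopping.
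\end{proof}

\section{Localized estimates for bounded inputs}\label{SecBdd}

The following proposition will control the main term of the iteration in Section \ref{SecSparse}.

\begin{proposition}\label{PropBdd}
Let $|f_j|\leq1$ on $Q_0=[0,1)^n$ for $1\leq j\leq n$. For every $R<\infty$ and $N\geq1$,
\[
\Big\|\max_{0\leq s<t\leq N}|\Pi_{s,t}(\vec f\,)|\Big\|_{L^R(Q_0)}\lesssim1.
\]
\end{proposition}

It follows from an estimate in two variables. Choose two distinct coordinates and call them $x$ and $y$. Write $\E^x_k,\E^y_k$ for the corresponding averaging operators. In this section, $\D_k$ denotes the rectangles of generation $k$ in the square $[0,1)^2$, and norms and integrals are taken over this square.

\begin{proposition}\label{PropArea}
Let $F,G$ be real functions on $[0,1)^2$, bounded by $1$. Put $F_k=\E^x_kF$ and $G_k=\E^y_kG$ for $0\leq k\leq N$, and let $A$ be the area of the sequences $(F_k)$ and $(G_k)$. For $0<\eps<1/6$, every integer $K\geq1$ and every measurable $E\subset[0,1)^2$,
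\begin{equation}\label{areaest}
\int_E\Sigma_K(A)\lesssim K^{4\eps}|E|^{1-6\eps}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PropBdd}]
We may assume that the $f_j$ are real and $R>1$. Estimate \eqref{areaest} bounds the weak $L^{1/(6\eps)}$ norm of $\Sigma_K(A)$ by a constant times $K^{4\eps}$. Taking $\eps$ small and using \eqref{rank}, we see that $\|V_{5/4}(A)\|_R\lesssim1$ for every $R<\infty$. Apply this to $F=f_j$ and $G=f_1$ in the variables $(x_j,x_1)$, with the other variables frozen. Lemma \ref{LemRough} for $X_k^j=\E^j_kf_j$, together with \eqref{lep}, gives the conclusion.
\end{proof}

The rest of the section is the proof of Proposition \ref{PropArea}. Put
\[
\delta=|E|>0,\qquad\kappa=\delta^2K^{-2}.
\]

\subsection{Construction of the blocks}
We define stopping times $0=\tau_0\leq\tau_1\leq\dots\leq N$ for the filtration generated by the $\D_k$. Suppose that $\tau_i=s<N$ on $Q\in\D_s$. Select the maximal rectangles $Q'\subset Q$, of generation $k\in(s,N]$, such that $k=N$ or
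\[
\frac1{|Q'|}\int_{Q'}\max_{s\leq l\leq k}|F_l-F_s|^2>\kappa^2.
\]
Put $\tau_{i+1}=k$ on $Q'$. Where $\tau_i=N$, put $\tau_{i+1}=N$.

The $\tau_i$ are stopping times for the filtration of $(F_k)$ and also for that of $(G_k)$. Doob's inequality and orthogonality therefore give
\begin{equation}\label{doob}
\sum_i\int\max_{\tau_i\leq l\leq\tau_{i+1}}|F_l-F_{\tau_i}|^2\leq4,
\end{equation}
and the same holds for $G$. The $i$-th integral in \eqref{doob} is at least $\kappa^2|\{\tau_{i+1}<N\}|$. Hence the number of blocks $\nu=\#\{i\geq0:\tau_i<N\}$ satisfies
\begin{equation}\label{count}
\int\nu\leq5\kappa^{-2}.
\end{equation}

Let $\sigma(k)$ be the largest $\tau_i$ not exceeding $k$, and define
\[
d_k=F_k-F_{\sigma(k)},\qquad d_k^*=\max_{\sigma(k)\leq l\leq k}|F_l-F_{\sigma(k)}|.
\]
Then $|d_k|\leq2$ and $d_0=d_N=0$. On each rectangle of $\D_k$, the time $\sigma(k)$ is constant, so $d_k$ and $d^*_k$ are functions of $y$ alone. By maximality in the selection, the average of $(d_k^*)^2$ over this rectangle is at most $\kappa^2$. Consequently
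\begin{equation}\label{small}
\E^y_{k+1}\big(d_k^2\big)\leq\E^y_{k+1}\big((d_k^*)^2\big)\leq D\kappa^2.
\end{equation}

At each point, choose at most $K$ intervals $[s_a,t_a)$ attaining $\Sigma_K(A)$. There are finitely many possibilities, so the choice can be made measurably. Put
\[
H_k=\one_E\sum_a\operatorname{sign}(A_{s_a,t_a})\one_{[s_a,t_a)}(k),\qquad0\leq k\leq N.
\]
Then $|H_k|\leq\one_E$, $H_N=0$ and $\sum_k|\Delta H_k|\leq2K$. Writing $F_k-F_{s_a}=d_k+(F_{\sigma(k)}-F_{s_a})$, we obtain
\begin{equation}\label{split}
\int_E\Sigma_K(A)\leq\Big|\sum_{k<N}\int H_kd_k\Delta G_k\Big|+\int_E\sum_a\Big|\sum_{k=s_a}^{t_a-1}(F_{\sigma(k)}-F_{s_a})\Delta G_k\Big|.
\end{equation}
Call the two terms on the right $\mathrm I$ and $\mathrm{II}$.

\subsection{The contribution inside the blocks}
We prove that $\mathrm I\lesssim\delta^{1-\eps}$. Introduce
\[
w_k=\delta+\max_{0\leq l\leq k}\E^y_l\one_E,\qquad h_k=w_k^{-1/2}H_k,\qquad B=3K\delta^{-1/2}.
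\]
Since $w_k$ is nondecreasing in $k$ and at least $\delta$, we have pointwise
\begin{equation}\label{hk}
|h_k|\leq B,\qquad\sum_k|\Delta h_k|\leq B.
\end{equation}
The function $w_k$ is constant in $y$ on intervals of generation $k$. Thus $w_k^{1/2}\Delta G_k$ is still a martingale difference in $y$. With $W_k=(\E^y_{k+1}-\E^y_k)(d_kh_k)$, it follows that
\[
\mathrm I=\Big|\sum_k\int W_k\,w_k^{1/2}\Delta G_k\Big|\leq\Big(\sum_k\|W_k\|_2^2\Big)^{1/2}\Big(\int w_N\sum_k|\Delta G_k|^2\Big)^{1/2}.
\]
By Doob's inequality, $\|w_N\|_{1/(1-\eps)}\lesssim\delta^{1-\eps}$. By Burkholder's inequality, $\sum_k|\Delta G_k|^2$ has bounded $L^{1/\eps}$ norm. The last integral is therefore $O(\delta^{1-\eps})$. Since $\kappa B^2=9\delta$, it remains to prove the following lemma.

\begin{lemma}\label{LemEnergy}
We have $\sum_{k<N}\|W_k\|_2^2\lesssim\delta^{1-\eps}+\kappa B^2$.
\end{lemma}

\begin{proof}
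Abbreviate $P_k=\E^y_{k+1}$ and put $\tilde d_k=d_k+\Delta F_k$. We have
\[
\|W_k\|_2^2=\|P_k(d_kh_k)\|_2^2-\|\E^y_k(d_kh_k)\|_2^2.
\]
Since $d_0=d_N=0$, shifting the index in the second term gives
\[
\sum_{k<N}\|W_k\|_2^2=\sum_{k<N}(J_k^1+J_k^2+J_k^3),
\]
where
\begin{align*}
J_k^1&=\|P_k(d_kh_k)\|_2^2-\|P_k(d_kh_{k+1})\|_2^2,\\
J_k^2&=\|P_k(d_kh_{k+1})\|_2^2-\|P_k(\tilde d_kh_{k+1})\|_2^2,\\
J_k^3&=\|P_k(\tilde d_kh_{k+1})\|_2^2-\|P_k(d_{k+1}h_{k+1})\|_2^2.
\end{align*}

\emph{The terms $J^1_k$.} Factor the difference of squares. By \eqref{small} and \eqref{hk},
\[
|P_k(d_k(h_k+h_{k+1}))|\leq2BD^{1/2}\kappa,\qquad|P_k(d_k\Delta h_k)|\leq2P_k|\Delta h_k|.
\]
Hence $\sum_kJ_k^1\lesssim\kappa B^2$.

\emph{The terms $J^2_k$.} For a real function $h$, let
\[
b_{k,l}(h)=\sum_{I,J}\frac1{|I||J|}\int_{I^2\times J^2}h(x,y)h(x,y')h(x',y)h(x',y')\,\d x\,\d x'\,\d y\,\d y'.
\]
Here $I$ runs over the $x$-intervals of generation $k$, and $J$ over the $y$-intervals of generation $l$. Let $\mu_l$ be the probability measure on triples $(x,y,y')$ which equals $|J|^{-1}\d x\,\d y\,\d y'$ on each of the sets $[0,1)\times J^2$. With $\Gamma(x,y,y')=h(x,y)h(x,y')$,
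\begin{equation}\label{box}
b_{k,l}(h)=\|\E^x_k\Gamma\|_{L^2(\mu_l)}^2.
\end{equation}
So $b_{k,l}$ is nonnegative and nondecreasing in $k$. By symmetry, it is nondecreasing in $l$ as well.

Now take $h=h_{k+1}$. Expanding the square in $J_k^2$ and dropping the term $-\|P_k(\Delta F_k\,h)\|_2^2$, we get
\[
J_k^2\leq-2\int d_k(x,y')\,\Delta F_k(x,y)\,\Gamma(x,y,y')\,\d\mu_{k+1}.
\]
For fixed $y,y'$, the product $d_k(x,y')\Delta F_k(x,y)$ is a martingale difference in $x$. We may therefore replace $\Gamma$ by $(\E^x_{k+1}-\E^x_k)\Gamma$. By \eqref{box}, the square of the $L^2(\mu_{k+1})$ norm of this function is
\[
b_{k+1,k+1}(h_{k+1})-b_{k,k+1}(h_{k+1})\leq b_{k+1,k+1}(h_{k+1})-b_{k,k}(h_{k+1})=:\beta_k.
\]
Moreover, by \eqref{small},
\[
\int|d_k(x,y')\Delta F_k(x,y)|^2\,\d\mu_{k+1}=\int P_k(d_k^2)|\Delta F_k|^2\leq D\kappa^2\|\Delta F_k\|_2^2.
\]
Thus $J_k^2\lesssim\kappa\|\Delta F_k\|_2\,\beta_k^{1/2}$. Since $h_N=0$, \eqref{hk} gives
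\[
\sum_{k<N}\beta_k\leq\sum_{k<N}\big|b_{k,k}(h_k)-b_{k,k}(h_{k+1})\big|\leq4B^3\sum_{k<N}\|\Delta h_k\|_1\leq4B^4.
\]
As $\sum_k\|\Delta F_k\|_2^2\leq1$, we conclude that $\sum_kJ_k^2\lesssim\kappa B^2$.

\emph{The terms $J^3_k$.} Let $U_k=\{\sigma(k+1)=k+1\}$, which is a union of rectangles of $\D_{k+1}$. Outside $U_k$ we have $d_{k+1}=\tilde d_k$. On $U_k$ we have $d_{k+1}=0$, and $\tilde d_k$ is the increment of $F$ over the block ending at $k+1$. By the Cauchy--Schwarz inequality and the choice of $w_{k+1}$,
\[
|P_k(\tilde d_kh_{k+1})|^2\leq\frac{P_k\one_E}{w_{k+1}}\,P_k(\tilde d_k^2\one_E)\leq P_k(\tilde d_k^2\one_E).
\]
Integrating over $U_k$ and summing, we obtain
\[
\sum_kJ_k^3\leq\int_E\sum_i|F_{\tau_{i+1}}-F_{\tau_i}|^2\lesssim\delta^{1-\eps}.
\]
The last step uses H\"older's inequality and Burkholder's inequality for the bounded martingale $(F_{\tau_i})_i$.
\end{proof}

\subsection{Reassembling the blocks}
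We turn to $\mathrm{II}$. Fix a point and one of the intervals $[s,t)=[s_a,t_a)$. Let $u_0=s$ and $u_M=t$, and let $u_1<\dots<u_{M-1}$ be the values of the stopping times lying strictly between them. Then
\begin{equation}\label{riemann}
\sum_{k=s}^{t-1}(F_{\sigma(k)}-F_s)\Delta G_k=\sum_{l=0}^{M-1}(F_{u_l}-F_s)(G_{u_{l+1}}-G_{u_l})-d_s(G_{u_1}-G_s).
\end{equation}

Define $r>2$ by $2/r=1-\eps$, and let $\omega(u,v)$ be the sum of the $r$-th powers of the $r$-variations of $(F_k)$ and $(G_k)$ on $[u,v]$. For $\Xi_{u,v}=(F_u-F_s)(G_v-G_u)$ we have $\Xi_{s,t}=0$ and
\[
|\Xi_{u,v}+\Xi_{v,z}-\Xi_{u,z}|=|F_v-F_u||G_z-G_v|\leq\omega(u,z)^{1-\eps}.
\]
By Lemma \ref{LemYoung}, the sum on the right of \eqref{riemann} is $O((M-1)^\eps\omega(s,t)^{1-\eps})$. The numbers $M-1$ for the different intervals add up to at most $\nu$. By H\"older's inequality in $a$, the total of these sums is $O(\nu^\eps\omega(0,N)^{1-\eps})$. By \eqref{lep} and \eqref{count}, their contribution to $\mathrm{II}$ is at most a constant times
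\[
\delta^{1-2\eps}\,\|\nu\|_1^\eps\,\big\|\omega(0,N)^{1-\eps}\big\|_{1/\eps}\lesssim\delta^{1-2\eps}\kappa^{-2\eps}=K^{4\eps}\delta^{1-6\eps}.
\]

It remains to treat the last term of \eqref{riemann}. Where $\tau_i<N$, put
\[
\phi_i=d^*_{\tau_{i+1}-1},\qquad\gamma_i=\max_{\tau_i\leq l\leq\tau_{i+1}}|G_l-G_{\tau_i}|,
\]
and put $\phi_i=\gamma_i=0$ elsewhere. The term in question is at most $2\max_i\phi_i\gamma_i$. Consider a rectangle of $\D_k$ on which $\tau_i<\tau_{i+1}=k$. On it, $\phi_i$ depends only on $y$, and $\gamma_i$ depends only on $x$. By \eqref{small}, the average of $\phi_i^2$ over it is at most $D\kappa^2$. Using \eqref{doob} for $G$, we find
\[
\int\max_i(\phi_i\gamma_i)^2\leq D\kappa^2\sum_i\int\gamma_i^2\leq4D\kappa^2.
\]
There are at most $K$ intervals, so these terms contribute $O(K\kappa)=O(\delta)$ to $\mathrm{II}$. In view of \eqref{split}, Proposition \ref{PropArea} is proved.

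\section{Proof of Theorem \ref{ThmSparse}}\label{SecSparse}

By monotone convergence, it suffices to treat the generations in a fixed range $[s,N]$, with constants independent of $s<N$. For $Q\in\D_k$ with $s\leq k<N$, define
\[
\Pi^*_Q=\one_Q\max_{k\leq u<t\leq N}|\Pi_{u,t}(\vec f\,)|.
\]
This function depends only on the restrictions of the $f_j$ to $Q$.

\subsection{Construction of the sparse collection}
For such a box $Q$, put
\[
g_0=|f_0|,\qquad g_j=\max_{k\leq l\leq N}\E^j_l|f_j|\quad(1\leq j\leq n).
\]
Doob's inequality gives $\av{g_j}_{p_j,Q}\lesssim\av{f_j}_{p_j,Q}$. Let $\mathcal I(Q)$ consist of the maximal boxes $Q'\subset Q$, of generation less than $N$, such that
\[
\av{g_j}_{p_j,Q'}>C_0\av{f_j}_{p_j,Q}\quad\text{for some }0\leq j\leq n.
\]
If $C_0$ is large enough in terms of the exponents, then
\begin{equation}\label{pack}
\sum_{Q'\in\mathcal I(Q)}|Q'|\leq\frac{|Q|}2.
\end{equation}
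Let $\mathcal S$ be the smallest collection which contains $\D_s$ and contains $\mathcal I(Q)$ whenever it contains $Q$. By \eqref{pack}, it is sparse. Theorem \ref{ThmSparse} follows by iterating the next lemma, starting from the boxes of $\D_s$. The iteration ends after at most $N-s$ steps.

\begin{lemma}\label{LemMain}
For every $Q$ as above,
\[
\int\Pi^*_Q|f_0|\leq C|Q|\prod_{j=0}^n\av{f_j}_{p_j,Q}+\sum_{Q'\in\mathcal I(Q)}\int\Pi^*_{Q'}|f_0|.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{LemMain}}
If some $f_j$ vanishes on $Q$, there is nothing to prove. By translation, anisotropic dilation and homogeneity, we may assume that $Q=[0,1)^n$ and $\av{f_j}_{p_j,Q}=1$ for all $j$.

Let $\mathcal L$ be the partition of $Q$ consisting of the boxes of $\mathcal I(Q)$ and the remaining boxes of generation $N$. The parent of each $L\in\mathcal L$ fails the stopping condition. Therefore
\begin{equation}\label{leaf}
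\av{g_j}_{p_j,L}\leq DC_0,\qquad L\in\mathcal L,\quad0\leq j\leq n.
\end{equation}
Let $\tau(x)$ be the generation of the box of $\mathcal L$ containing $x$. On $Q$ we have
\[
\Pi_Q^*\leq\Pi^\tau+\sum_{Q'\in\mathcal I(Q)}\Pi^*_{Q'},\qquad\Pi^\tau:=\max_{0\leq u<t\leq\tau}|\Pi_{u,t}(\vec f\,)|.
\]
So we must show that $\int_Q\Pi^\tau|f_0|\lesssim1$.

By \eqref{adm}, we can choose $\eps>0$ such that
\begin{equation}\label{room}
\frac{1+\eps}{p_0}+\sum_{1\leq j\leq n,\ j\neq i}\frac{(1+\eps)^2}{p_j}\leq1,\qquad i=1,\dots,n.
\end{equation}
Let $R$ be the exponent dual to $1+\eps$. For $a=(a_1,\dots,a_n)\in\Z_{\geq0}^n$, let $\vec f^{\,a}$ be the tuple obtained by applying Lemma \ref{LemTrunc} to each $f_j$, in the $j$-th variable, on the range $[0,N]$ and with $\lambda=2^{a_j}$. Define
\[
Z=\sum_a2^{-(1+\eps)|a|}\max_{0\leq u<t\leq N}|\Pi_{u,t}(\vec f^{\,a})|.
\]
Proposition \ref{PropBdd} gives
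\[
\|Z\|_{L^R(Q)}\lesssim\sum_a2^{-\eps|a|}\lesssim1.
\]

Put $m_j=\max_{0\leq l\leq\tau}\E^j_l|f_j|$. Given $x\in Q$, let $a_j$ be the least nonnegative integer with $m_j(x)\leq2^{a_j}$. By Lemma \ref{LemTrunc}, replacing $\vec f$ with $\vec f^{\,a}$ does not change $\Pi_{u,t}$ at $x$ when $0\leq u<t\leq\tau(x)$. Since $2^{a_j}\leq2(1+m_j(x))$, we obtain the pointwise bound
\[
\Pi^\tau\lesssim Z\prod_{j=1}^n(1+m_j)^{1+\eps}.
\]
By H\"older's inequality, it now suffices to prove that
\begin{equation}\label{positive}
\int_Q|f_0|^{1+\eps}\prod_{j=1}^n(1+m_j)^{(1+\eps)^2}\lesssim1.
\end{equation}

We use the following case of Finner's inequality \cite{Fi}. On a product of $n$ probability spaces, let $v_0,\dots,v_n$ be nonnegative functions, with $v_j$ independent of the $j$-th variable for $j\geq1$. If $1/r_0+\sum_{j\geq1,\,j\neq i}1/r_j\leq1$ for $i=1,\dots,n$, then
\[
\int\prod_{j=0}^nv_j\leq\prod_{j=0}^n\|v_j\|_{r_j}.
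\]
On each $L\in\mathcal L$, the function $m_j$ is independent of $x_j$ and satisfies $m_j\leq g_j$. By \eqref{room}, Finner's inequality applies on $L$ with $r_0=p_0/(1+\eps)$ and $r_j=p_j/(1+\eps)^2$. By \eqref{leaf}, the average over $L$ of the integrand in \eqref{positive} is $O(1)$. Summing over $\mathcal L$ proves \eqref{positive}, and hence the lemma.

\section{Proof of Corollary \ref{CorLp}}\label{SecCor}

\subsection{The case $q>1$}
Let $q_0$ be the exponent dual to $q$. For each $i\geq1$,
\[
\frac1{q_0}+\sum_{1\leq j\leq n,\ j\neq i}\frac1{q_j}=1-\frac1{q_i}<1.
\]
Hence there is an admissible tuple with $p_j<q_j$ for $0\leq j\leq n$. Let $\mathcal M_pf=\sup_{Q\in\D}\av f_{p,Q}\one_Q$. For every sparse $\mathcal S$, the disjointness of the sets $E_Q$ gives
\[
\sum_{Q\in\mathcal S}|Q|\prod_{j=0}^n\av{f_j}_{p_j,Q}\leq2\int\prod_{j=0}^n\mathcal M_{p_j}f_j\lesssim\prod_{j=0}^n\|f_j\|_{q_j}.
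\]
The claim follows from Theorem \ref{ThmSparse} by duality.

\subsection{The case $q\leq1$}
Choose $\theta>1/q$, so that the previous case applies to the exponents $\theta q_1,\dots,\theta q_n$. Normalize $\|f_j\|_{q_j}=1$. By monotone convergence, we may replace $\Pi^*$ by its restriction to a finite range of generations.

For $t>0$, let $f_{j,t}$ be given by Lemma \ref{LemTrunc} on this range, in the $j$-th variable, with $\lambda=t^{1/q_j}$. Put $u_j=(\mathrm M_jf_j)^{q_j}$. At points where all $u_j\leq t$, replacing the $f_j$ by the $f_{j,t}$ does not change $\Pi^*$. Moreover, $|f_{j,t}|^{q_j}\lesssim\min\{t,u_j\}$. Chebyshev's inequality and the previous case yield
\[
|\{\Pi^*(\vec f\,)>t^{1/q}\}|\lesssim\sum_{j=1}^n|\{u_j>t\}|+t^{-\theta}\prod_{j=1}^n\Big(\int\min\{t,u_j\}^\theta\Big)^{q/q_j}.
\]
The exponents $q/q_j$ add up to one, so the product is at most the sum of the $n$ integrals. Finally, integrate in $t$, using
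\[
\int_0^\infty t^{-\theta}\min\{t,u\}^\theta\,\d t=\frac{\theta}{\theta-1}\,u.
\]
This gives $\|\Pi^*(\vec f\,)\|_q^q\lesssim\sum_j\|u_j\|_1\lesssim1$. Corollary \ref{CorLp} is proved, and with it Theorem \ref{ThmMain}.

\begin{thebibliography}{99}

\bibitem{Be} F. Bernicot, \emph{Fiber-wise Calder\'on--Zygmund decomposition and application to a bi-dimensional paraproduct}, Illinois J. Math. \textbf{56} (2012), 415--422.

\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. \textbf{390} (2021), 107863.

\bibitem{CDO} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. Lond. Math. Soc. (2) \textbf{98} (2018), 369--392; arXiv:1603.05317.

\bibitem{DeT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.

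\bibitem{DMT} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for paraproducts}, Rev. Mat. Iberoam. \textbf{28} (2012), 857--878.

\bibitem{DR} P. Durcik and J. Roos, \emph{Averages of simplex Hilbert transforms}, Proc. Amer. Math. Soc. \textbf{149} (2021), 633--647.

\bibitem{DST} P. Durcik, L. Slav\'ikov\'a and C. Thiele, \emph{Local bounds for singular Brascamp--Lieb forms with cubical structure}, Math. Z. \textbf{302} (2022), 2375--2405.

\bibitem{DuT} P. Durcik and C. Thiele, \emph{Singular Brascamp--Lieb inequalities with cubical structure}, Bull. Lond. Math. Soc. \textbf{52} (2020), 283--298.

\bibitem{Fi} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{Gu} M. Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. \textbf{216} (2004), 86--140.

\bibitem{Hu} B. Hu, \emph{Sparse domination and an extended $L^p$ range for the trilinear Hilbert transform}, preprint (2026), arXiv:2610.39096.

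\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. \textbf{360} (2008), 6711--6742.

\bibitem{Ko} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. \textbf{28} (2012), 1143--1164.

\bibitem{KS} V. Kova\v c and K. A. \v Skreb, \emph{One modification of the martingale transform and its applications to paraproducts and stochastic integrals}, J. Math. Anal. Appl. \textbf{426} (2015), 1143--1163.

\bibitem{KZ} V. Kova\v c and P. Zorin-Kranich, \emph{Variational estimates for martingale paraproducts}, Electron. Commun. Probab. \textbf{24} (2019).

\bibitem{Le} D. L\'epingle, \emph{La variation d'ordre $p$ des semi-martingales}, Z. Wahrscheinlichkeitstheorie Verw. Gebiete \textbf{36} (1976), 295--316.

\bibitem{Ly} T. Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoam. \textbf{14} (1998), 215--310.

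\bibitem{OA} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{St} M. Stip\v ci\'c, \emph{$T(1)$ theorem for dyadic singular integral forms associated with hypergraphs}, J. Math. Anal. Appl. \textbf{481} (2020), 123496.

\bibitem{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936), 251--282.

\end{thebibliography}

\end{document}
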